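# Nilpotent Lie groups are not determined by their C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the isomorphism problem for C\*-algebras of simply connected nilpotent Lie groups in the negative. In every dimension at least 7 there is a continuum of pairwise non-isomorphic such groups with the same C\*-algebra. We also classify the C\*-algebras of regular (Métivier) two-step groups: the dimensions of the group and of its centre form a complete invariant. The main tool is a uniqueness theorem, by which a continuous family of quantizations is determined by its Weyl law and its index.

## 1. Introduction

All nilpotent Lie groups in this paper are connected and simply connected. The following problem was stated by Lin and Ludwig [LL] and by I. and D. Beltiţă [BB1]. It is recorded as open in [BB3].

> If G and G′ are nilpotent Lie groups and C\*(G) ≅ C\*(G′), is G ≅ G′?

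**Previous results.**

- The answer is yes if dim G ≤ 5, if G is threadlike, if G is the free two-step group of dimension 6, or if G is a Heisenberg group times a vector group [BB1].
- Heisenberg groups are determined among all simply connected Lie groups by their unitary duals [BB2].
- There are non-isomorphic 7-dimensional nilpotent groups with homeomorphic unitary duals [BB2]. Isomorphic C\*-algebras were known for certain solvable, non-nilpotent groups [LL].
- The analogous problems have positive answers for enveloping algebras of nilpotent Lie algebras [CPRW] and for finitely generated torsion-free two-step nilpotent groups [ER].
- For regular two-step groups, Cren [Cr] described the kernel of the trivial representation of C\*(G) as a crossed product of a field of Toeplitz algebras. He also obtained local triviality of the osculating C\*-algebras on manifolds of H-type, where the osculating groups themselves form a locally trivial bundle.

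**New results.** For 0 < λ ≤ 1 let 𝔤_λ be the Lie algebra with basis e₁, e₂, e₃, f₁, f₂, f₃, ζ and nonzero brackets

$$[e_1,e_2]=f_3,\qquad [e_2,e_3]=f_1,\qquad [e_3,e_1]=f_2,$$
$$[e_1,f_1]=\zeta,\qquad [e_2,f_2]=\lambda\zeta,\qquad [e_3,f_3]=-(1+\lambda)\zeta .$$

**Theorem A.** *For each k ≥ 0, the nilpotent Lie groups G_λ × ℝᵏ (0 < λ ≤ 1) are pairwise non-isomorphic, and their C\*-algebras are all isomorphic.*

Seven is the least possible dimension for an infinite family, because there are only finitely many nilpotent Lie algebras of dimension at most 6.

Theorem A is a case of a general result. Let 𝔤 be a nonabelian nilpotent Lie algebra with centre 𝔷, and put 𝔥 = 𝔤/𝔷. Choose a linear splitting 𝔤 = 𝔥 ⊕ 𝔷. Applying θ ∈ 𝔷\* to the 𝔷-component of the bracket gives a 2-cocycle ω_θ on 𝔥. Call G **regular** if ω_θ is nondegenerate for every θ ≠ 0. Equivalently, every irreducible representation that is nontrivial on the centre is square-integrable modulo the centre [MW]. In step two these are the regular groups of [Cr], and they include all groups of H-type.

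**Theorem B.** *Let G and G′ be regular nilpotent Lie groups, of any step, whose centres have the same dimension. Suppose there is an isomorphism 𝔤/𝔷 ≅ 𝔤′/𝔷′ under which some ω_θ and some ω′_θ′ define the same orientation. Then C\*(G) ≅ C\*(G′).*

So the regular groups with given 𝔥 and given dim 𝔷 have at most two C\*-algebras up to isomorphism. They have only one if dim 𝔥 ≡ 2 mod 4 (replace θ by −θ), or if 𝔥 has an automorphism of negative determinant.

**Theorem C.** *Let G be a regular two-step group and let G′ be any nilpotent Lie group. The following are equivalent.*

1. *C\*(G) ≅ C\*(G′).*
2. *C\*(G) and C\*(G′) are Morita equivalent.*
3. *The unitary duals of G and G′ are homeomorphic.*
4. *G′ is regular and two-step, dim G′ = dim G, and dim 𝔷′ = dim 𝔷.*

A manifold with a distribution is *polycontact* if all its osculating groups are regular two-step groups. These groups may change isomorphism type from point to point.

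**Corollary D.** *On every polycontact manifold, the continuous field of C\*-algebras of the osculating groups is locally trivial.*

We do not decide whether there is a counterexample in dimension 6, or whether the orientation hypothesis in Theorem B is needed.

**Method.** Along each ray in 𝔷\*, the algebra C\*(G) deforms C\*(H) into the compact operators, where H is the group of 𝔥. In step two this is the polar description used in [Cr]. We show that such a family of deformations is determined by its eigenvalue asymptotics and an index. Rescaling the rays normalizes the asymptotics. Twisting by a line bundle reduces the index to a sign.

The proof of the uniqueness theorem follows Schafhauser's trace-kernel strategy [Sc]. Hua and White [HW] proved a related theorem for maps into ultraproducts of matrix algebras. Here the trace is unbounded, and the conjugating unitary must be continuous in both the direction and the deformation parameter.

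## 2. The uniqueness theorem and four lemmas

Let 𝒦 be the compact operators on ℓ². A superscript + denotes adjoining a new unit. Let Y be a compact subset of a Euclidean space, and let Z = Y × [1,∞), with points z = (y,t). Put

$$\mathfrak B=\mathfrak B_Y=C_b(Z,\mathcal K)/C_0(Z,\mathcal K).$$

All limits as t → ∞ are **uniform in y**. We often use the same letter for an element and a lift of it. Since C₀(Z,𝒦) is contractible, evaluation at any fixed t defines a map

$$\operatorname{ind}:K_0(\mathfrak B)\cong K_0(C_b(Z,\mathcal K))\to K_0(C(Y,\mathcal K))=K^0(Y).$$

For T ∈ 𝒦, let N(ε,T) be the number of singular values of T larger than ε.

Let M be a von Neumann algebra with separable predual and a faithful normal semifinite trace τ. Put N_τ(ε,a) = τ(1_{(ε,∞)}(|a|)). Let K_τ ⊂ M be the C\*-algebra of those a for which N_τ(ε,a) is finite for all ε > 0.

Let A ⊂ K_τ be a C\*-subalgebra. A \*-homomorphism φ: A → 𝔅 **satisfies the Weyl law** if

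$$t^{-1}N(\varepsilon,\varphi(a)(y,t))\longrightarrow N_\tau(\varepsilon,a)\tag{W}$$

for all a ∈ A and all ε > 0 at which N_τ(·,a) is continuous.

**Theorem 2.1.** *Let A ⊂ K_τ be separable, nuclear and weakly dense in M. Assume that A satisfies the universal coefficient theorem (UCT), that K₀(A) is free, and that K₁(A) = 0. Let φ, ψ: A → 𝔅 be \*-homomorphisms satisfying the Weyl law, with ind∘K₀(φ) = ind∘K₀(ψ). Then there is a unitary u ∈ 1 + 𝔅 with uφ(a)u\* = ψ(a) for all a ∈ A.*

### The ideal of density zero

Both N and N_τ satisfy

$$N(\varepsilon+\varepsilon',T+T')\le N(\varepsilon,T)+N(\varepsilon',T').\tag{2.1}$$

For T ∈ 𝒦, x ∈ 𝔅 and a ∈ K_τ, define

$$\delta_t(T)=\inf_{\varepsilon>0}\big(\varepsilon+N(\varepsilon,T)/t\big),\qquad \delta(x)=\limsup_{t\to\infty}\ \sup_y\ \delta_t(x(y,t)),$$
$$\delta_\tau(a)=\inf_{\varepsilon>0}\big(\varepsilon+N_\tau(\varepsilon,a)\big).$$

These functions are subadditive, invariant under adjoints, and bounded by the norm. They satisfy δ(axb) ≤ max(1,‖a‖‖b‖) δ(x). Hence

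$$J=\{x:\delta(x)=0\}=\{x: N(\varepsilon,x(y,t))=o(t)\text{ for all }\varepsilon>0\}$$

is a closed ideal of 𝔅. The function δ defines a metric on 𝔅/J, for which the algebraic operations are uniformly continuous on bounded sets.

By (2.1), the relation (W) between an element a ∈ K_τ and an element x ∈ 𝔅 depends only on x + J. It also passes to simultaneous limits in δ_τ and δ.

**Lemma 2.2.** *Let f₁, f₂, … be bounded nonnegative functions on [1,∞)² such that*

$$\lim_{j\to\infty}\ \limsup_{t\to\infty}\ \sup_{s\in[j,j+1]}f_k(s,t)=0\quad\text{for each }k.$$

*Then there is a continuous function s(t) → ∞ such that f_k(s(t),t) → 0 for all k.*

*Proof.* Choose T_j increasing to ∞ such that, for k ≤ j and t ≥ T_j, the supremum exceeds its limsup by at most 1/j. Let s be piecewise linear with s(T_j) = j. ∎

It follows that **norm-bounded δ-Cauchy sequences in 𝔅/J converge**. Indeed, interpolate bounded lifts x_j linearly to a path x_s, and put ε_k = sup_{j≥k} δ(x_j − x_k). Apply the lemma to

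$$f_k(s,t)=\big(\sup_y\delta_t((x_s-x_k)(y,t))-2\varepsilon_k\big)_+ .$$

Then x(y,t) = x_{s(t)}(y,t) satisfies δ(x − x_k) ≤ 2ε_k.

### Moving a separable subalgebra

**Lemma 2.3.** *Let S ⊂ 𝔅 be a separable C\*-subalgebra.*

*(a) There is a contraction v ∈ 𝔅 with v² = 0 and v\*vc = c for all c ∈ S. In particular, Sv = 0.*

*(b) If S ⊂ J, there is a continuous nondecreasing function R(t) = o(t) with the following property. Suppose e ∈ 𝔅⁺ has a lift with dim ker(1 − e(y,t)) ≥ R(t) for large t. Then v can be chosen in J with ev = v.*

*Proof.* We first show that every open cover of Z has a countable open refinement (U_i) in which each set meets at most ν sets of the refinement. Here ν depends only on the ambient dimension.

Let 10ϱ(z) be the supremum of the radii r ≤ 1 such that B(z,r) ∩ Z lies in a member of the cover. The function ϱ is positive and 1/10-Lipschitz. Choose a maximal family of disjoint balls B(z_i, ϱ(z_i)/4), with z_i = (y_i,t_i) ∈ Z. By maximality the sets U_i = B(z_i, ϱ(z_i)) ∩ Z cover Z. If two of them meet, their radii have ratio at most 11/9. Comparison of volumes gives ν.

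Let b ≥ 0 lift a strictly positive element of S, and choose a positive function ε(t) → 0. In case (a), put e = 1. In case (b), let ε(t) tend to zero so slowly that N(ε(t), b(y,t)) ≤ r(t) for some continuous nondecreasing r(t) = o(t). Put R(t) = (2ν+1) r(t+2).

Take the cover so fine that on U_i the coordinate t varies by less than 1, and b and e vary by less than 1/t_i. Let p_i be the spectral projection of b(z_i) for (ε(t_i),∞). Choose successively partial isometries v_i with v_i\*v_i = p_i such that the range of v_i

- lies in ker(1 − e(z_i)), and
- is orthogonal to the range of p_j, and to that of v_j if it is already chosen, whenever U_j meets U_i.

The dimension hypothesis permits this when t_i is large. For the remaining indices put v_i = 0.

Let (ρ_i) be a partition of unity subordinate to (U_i), and set v = Σ ρ_i^{1/2} v_i. Then v² = 0, and v\*v = Σ ρ_i p_i for large t. So v is a contraction, (1 − v\*v)b → 0, and (1 − e)v → 0. In case (b) the rank of v is o(t). Finally, cv = cv\*v·v = 0 for c ∈ S. ∎

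If v² = 0, put Rot(v) = exp(π(v − v\*)/2), which is a unitary. If also v\*vc = c, then v\*c = 0, so v − v\* maps c to vc and vc to −c. Therefore

$$\operatorname{Rot}(v)\,c=vc.\tag{2.2}$$

**Lemma 2.4.** *The composition K₀(J) → K₀(𝔅) → K⁰(Y) is injective.*

*Proof.* Let κ = [p] − [p₀], where p ∈ M_k(J⁺) is a projection with scalar part p₀. Apply Lemma 2.3(b) to the algebra generated by the entries of p − p₀, with

$$e(t)=\operatorname{diag}\big(\chi(R(t)+2-j)\big)_{j\ge1},\qquad \chi(s)=\min(1,\max(0,s)).$$

After conjugating by Rot(v) ∈ 1 + J, we may assume that p − p₀ = e(p − p₀)e.

The support projections Q_t of e(t) increase with t and have rank o(t). By functional calculus, p lifts for t ≥ t₀ to a continuous field of projections P(y,t) ∈ p₀ + M_k(Q_t𝒦Q_t).

Two close projections P, P′ are conjugated by the unitary polar part of P′P + (1−P′)(1−P). Composing these unitaries over short t-intervals gives a continuous field of unitaries W(y,t) ∈ 1 + M_k(Q_t𝒦Q_t) that conjugates P(y,t₀) to P(y,t). Since rank Q_t = o(t), this field defines a unitary in M_k(J⁺).

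Thus κ is the image of [P(·,t₀)] − [p₀] = ind κ under the embedding C(Y,𝒦) → J by functions constant in t. So ind κ = 0 implies κ = 0. ∎

### Comparing projections

We use the following case of Michael's selection theorem [Mi, Theorem 1.2].

> Let X be metrizable of dimension at most d. Let T: X → 𝒦 be continuous, of finite rank at least d+1 at every point. Then any continuous field of unit vectors ξ(x) ∈ ran T(x), defined on a closed (possibly empty) subset, extends to such a field on X.

His theorem applies because the unit spheres of the ranges are lower semicontinuous, equi-locally contractible and (d−1)-connected.

A projection p ∈ 𝔅/J **has density c** if N(ε,p(y,t))/t → c for all 0 < ε < 1.

**Lemma 2.5.** *Let p, q ∈ 𝔅/J be projections of the same density c ∈ (0,∞). Then there is a partial isometry from p to q. If Y′ ⊂ Y is closed, it can be chosen to extend any given partial isometry between the restrictions of p and q to Y′.*

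*Proof.* Take positive contractive lifts of p and q. Apply to them a continuous function [0,1] → [0,1] that vanishes exactly on [0,½] and fixes 1. This gives lifts P and Q of rank ct + o(t).

Over Y′, lift the given partial isometry to a contraction of the form V = QV₀P. Since V\*V ≡ P modulo J, we have N(ε,V) = ct + o(t) for 0 < ε < 1, and rank V = ct + o(t). Hence the pointwise polar part U of V satisfies δ_t(U − V) → 0.

Let d = dim Z. Choose a nondecreasing sequence t_j ∼ j/c such that P, Q and V have rank at least j + d when t ≥ t_j. By Michael's theorem, choose successively continuous orthonormal vectors ξ_j ∈ ran V\* over Y′ × [t_j,∞). At step j the theorem is applied to (1 − Σ_{i<j} ξ_iξ_i\*)V\*.

The vectors η_j = Uξ_j ∈ ran Q are orthonormal. They are also continuous: if ξ_j(z₀) = |V(z₀)|ξ, then η_j(z) − V(z)ξ → 0 as z → z₀.

In the same way, extend the ξ_j and the η_j to continuous orthonormal systems in ran P and ran Q over Y × [t_j,∞). If Y′ is empty, only this last step is needed. With χ as above, put

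$$w(y,t)=\sum_j\chi(t-t_j)\,\eta_j\xi_j^*.$$

This is a continuous field of contractions. The operators w\*w and ww\* differ from the range projections of P and Q by operators of rank o(t). So w is a partial isometry from p to q in 𝔅/J. Over Y′, the operator w − U has rank o(t), so w has the required restriction. ∎

## 3. Proof of Theorem 2.1

### Step 1. Conjugacy modulo J

The algebra M is injective. Being semifinite, it is a countable direct sum of algebras M₀ ⊗ B(ℋ), on each of which τ is the product of a finite trace and the usual trace. By Connes' theorem [Co1], each M₀ is hyperfinite. So there are finite-dimensional C\*-algebras F₁ ⊂ F₂ ⊂ ⋯ ⊂ K_τ whose union is weakly dense in M. Let 1_k be the unit of F_k.

If C ⊂ K_τ is any C\*-subalgebra weakly dense in M, then its unit ball is δ_τ-dense in that of K_τ. To see this, note that M ∩ L²(τ) is norm dense in K_τ and that δ_τ(a) ≤ 2‖a‖₂^{2/3}. The algebra C has an approximate unit (f_i) in L²(τ). For a contraction x ∈ M ∩ L²(τ) we have f_i x → x in L². By Kaplansky's theorem, each f_i x is an L²-limit of elements f_i c with c in the unit ball of C.

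This applies both to A and to the closure of ⋃F_k.

The Weyl law gives δ(φ(a)) ≤ δ_τ(a). By density and completeness, φ modulo J extends to a \*-homomorphism φ̄: K_τ → 𝔅/J that satisfies the same inequality and (W). In particular, if e ∈ K_τ is a projection, then φ̄(e) has density τ(e). Define ψ̄ in the same way.

For w ∈ 𝔅/J and a ∈ K_τ, consider the relations

$$w\bar\varphi(a)=\bar\psi(a)w,\qquad w^*w\,\bar\varphi(a)=\bar\varphi(a),\qquad ww^*\bar\psi(a)=\bar\psi(a).\tag{3.1}$$

Call a partial isometry from φ̄(1_k) to ψ̄(1_k) a *k-intertwiner* if it satisfies (3.1) on F_k. Let e^α_{ij} be matrix units of F_k. The formula

$$w=\sum_{\alpha,i}\bar\psi(e^\alpha_{i1})\,w^\alpha\,\bar\varphi(e^\alpha_{1i})$$

identifies k-intertwiners with families of partial isometries w^α from φ̄(e^α₁₁) to ψ̄(e^α₁₁). So Lemma 2.5 gives a k-intertwiner w_k for each k.

Now apply that lemma to the pair Y × {0,1} ⊂ Y × [0,1]. It gives a k-intertwiner over Y × [0,1] with end values w_k and w_{k+1}φ̄(1_k). Add s·w_{k+1}(1 − φ̄(1_k)) to it, where s is the coordinate on [0,1]. The result is a contraction W_k with end values w_k and w_{k+1}, and it satisfies (3.1) on F_k.

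Fix contractive lifts of the w_k. Lift each W_k to a contraction with these end values. This is possible: correct any lift by linear interpolation of its two end errors, which lie in J, and then apply T ↦ T·max(1,|T|)⁻¹.

Concatenating the lifts gives a continuous field of contractions W(s,y,t), s ≥ 1. Let a ∈ F_k and j ≥ k. Then the errors in (3.1), computed with fixed lifts of φ̄(a) and ψ̄(a), tend to 0 in δ_t uniformly for s ∈ [j,j+1].

Apply Lemma 2.2 to these errors for all matrix units of all the F_k. The resulting contraction w(y,t) = W(s(t),y,t) in 𝔅 satisfies (3.1) on ⋃F_k. By δ-continuity it satisfies (3.1) on K_τ, and hence on A.

It remains to replace w by a unitary. Take v from Lemma 2.3(a) for S = C\*(w). Then v\*vw = w and (vw)² = 0. By (2.2), the unitary u = Rot(v)\* Rot(vw) satisfies uφ(a) ≡ wφ(a) modulo J. Since every element of A is a product, uφ(a)u\* ≡ wφ(a)w\* ≡ ψ(a) modulo J.

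Conjugation changes neither the Weyl law nor the index. **We may therefore assume that φ(a) − ψ(a) ∈ J for all a ∈ A.**

### Step 2. A separable purely large extension

Let φ⁺: A⁺ → 𝔅⁺ be the unital extension of φ. It is injective modulo J, by (W) and faithfulness of τ.

**Claim.** *Let x ∈ φ⁺(A⁺) + J be positive with ‖x + J‖ > 1, and let b ∈ J be a positive contraction. Then there is a contraction v ∈ J with*

$$v^*xv=b,\qquad b\,x^{1/2}v=0.\tag{3.2}$$

Write x ≡ φ⁺(a) modulo J, and choose η > 0 with ‖a‖ > 1 + η. For some c > 0 and all large t, the spectral subspace of x(y,t) for (1+η,∞) has dimension at least ct. Indeed, if the scalar part of a exceeds 1 + η, this dimension is infinite. Otherwise, apply (W) to the nonzero element (a − 1 − η)₊ of A.

Let g be a continuous function equal to 0 on [0,1] and to 1 on [1+η,∞). Lemma 2.3(b), with S = C\*(b) and e = g(x), gives a contraction v₀ ∈ J. Put v = max(1,x)^{−1/2} v₀ b^{1/2}. Since g(x)v₀ = v₀, we have x^{1/2}v = v₀b^{1/2}. This proves the claim.

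Let I₀ = J ∩ C\*(φ(A),ψ(A)). The pair (φ,ψ) induces a map K₀(A) → K₀(I₀), whose composition with K₀(I₀) → K₀(𝔅) is K₀(φ) − K₀(ψ). By the index hypothesis and Lemma 2.4, its composition with K₀(I₀) → K₀(J) is zero.

Since K₀(A) is countable, the map is already zero into K₀(I₁) for some separable I₁ with I₀ ⊂ I₁ ⊂ J. We may take I₁ invariant under multiplication by φ(A).

Construct separable invariant subalgebras I₁ ⊂ I₂ ⊂ ⋯ ⊂ J as follows. Take a countable dense set of pairs (x,b) as in the claim, with x ∈ φ⁺(A⁺) + I_k and b ∈ I_k. Include in I_{k+1} a solution v of (3.2) for each pair.

Let I be the closure of ⋃I_k, and put E = φ⁺(A⁺) + I. Then:

**(i)** The Cuntz pair φ, ψ: A → M(I) has class zero in KK(A,I). Indeed, by the UCT and our hypotheses, KK(A,I) = Hom(K₀(A),K₀(I)).

**(ii)** For positive x ∈ E with ‖x + I‖ > 1 and any positive contraction b ∈ I, the equations (3.2) can be solved to any accuracy by contractions v ∈ I.

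For x as in (ii), the hereditary subalgebra D = closure(xIx) is full in I, by the first equation of (3.2).

It is also stable. The Hjelmborg–Rørdam criterion [HR, Theorem 2.1 and Proposition 2.2] says that a separable algebra D is stable if, for each positive b ∈ D, there are d ∈ D with both d\*d − b and (d\*d)(dd\*) arbitrarily small. For a positive contraction b ∈ D, take d = x^{1/2} v b^{1/k}, with v from (ii) and k large.

Taking x = 2 shows that I is stable. Taking x to be a multiple of cc\* shows that closure(cIc\*) is stable and full in I for every c ∈ E∖I. So the unital extension 0 → I → E → A⁺ → 0 is *purely large*.

### Step 3. Exact conjugacy

We use two published theorems.

> **Elliott–Kucerovsky** [EK, Theorem 6]. A purely large unital extension of a separable nuclear algebra C by a separable stable algebra I is unitarily equivalent to its sum with the trivial extension defined by any unital \*-homomorphism C → M(I).

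> **Dadarlat–Eilers** [DE, §3]. Let A and I be separable, with I stable. If a Cuntz pair (φ,ψ) has class zero in KK(A,I), there are a \*-homomorphism σ: A → M(I) and a norm-continuous path of unitaries u_s ∈ 1 + M₂(I) with u_s(φ⊕σ)(a)u_s\* → (ψ⊕σ)(a) for all a.

We must remove σ. This is an instance of Szabó's KK-uniqueness theorem [Sz]. We include a direct argument for what we need.

By the first theorem, applied to the infinite repeat of σ⁺, there is an adjointable isometry W: ℓ² ⊗ I → I such that W(1⊗σ(a)) − φ(a)W is compact for every a. Let ξ_r be a continuous path of unit vectors in ℓ² tending weakly to 0. Define isometries v_r ∈ M(I) by v_r c = W(ξ_r ⊗ c). As r → ∞,

$$\|v_r\sigma(a)-\varphi(a)v_r\|\to0\quad(a\in A),\qquad \|cv_r\|\to0\quad(c\in I).$$

Write ≈ for equality up to a norm error tending to 0 as s → ∞. Choose a continuous approximate unit h_s of I that is quasicentral for φ(A), and hence for ψ(A). Let it run fast enough that h_s c ≈ c ≈ c h_s for each entry c of u_s − 1. Then choose a continuous function r(s) → ∞ fast enough that h_s v_{r(s)} ≈ 0. Both choices are possible because the paths are compact on bounded intervals.

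Put Φ = φ⊕σ and Ψ = ψ⊕σ. The row V_s = (h_s, v_{r(s)}) satisfies

$$V_s^*V_s\approx h_s^2\oplus1,\qquad V_s\Phi(a)\approx\varphi(a)V_s,\qquad V_s\Psi(a)\approx\psi(a)V_s .$$

The last relation uses (ψ(a) − φ(a))v_r → 0.

Set w_s = 1 + V_s(u_s − 1)V_s\* ∈ 1 + I. The first relation gives w_s\*w_s ≈ 1 ≈ w_s w_s\*. The other two give

$$\begin{aligned}w_s\varphi(a)-\psi(a)w_s&\approx\varphi(a)-\psi(a)+V_s\big[(u_s-1)\Phi(a)-\Psi(a)(u_s-1)\big]V_s^*\\&\approx\varphi(a)-\psi(a)+h_s\big(\psi(a)-\varphi(a)\big)h_s\approx0 .\end{aligned}$$

The left side lies in I, so its norm is the same in M(I) and in 𝔅.

Lift (w_s) to a bounded norm-continuous path in 1 + C_b(Z,𝒦). Apply Lemma 2.2 to the norms of the errors in unitarity and in intertwining, for a countable dense set of a ∈ A. Its hypothesis holds by norm continuity in s. Then u(y,t) = w_{s(t)}(y,t) defines a unitary in 1 + 𝔅 with uφ(a) = ψ(a)u for all a. This proves Theorem 2.1. ∎

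## 4. Fields of twisted group algebras

Fix a nilpotent Lie algebra 𝔥 of dimension 2n > 0, with an inner product and an orientation. These determine Lebesgue measure and the Pfaffian Pf. Let H be the group of 𝔥, and let Ω be the vector space of real 2-cocycles on 𝔥.

For s ∈ [0,1] and ω ∈ Ω, give 𝔥 ⊕ ℝ the nilpotent Lie bracket

$$[(x,a),(x',a')]=(s[x,x'],\ \omega(x,x')).$$

Let A_{s,ω} be the quotient of the corresponding group C\*-algebra in which exp(0,a) acts as e^{ia}. Through f ↦ ∫ f(x) exp(x,0) dx, it is a completion of the Schwartz space 𝒮(𝔥) under a twisted convolution. In particular, A_{1,0} = C\*(H) and A_{0,0} = C₀(𝔥\*).

These algebras form a continuous field over [0,1] × Ω, and continuous maps into 𝒮(𝔥) are continuous sections. This is the standard argument of [Ri]. The algebras are the fibres of a C₀([0,1]×Ω)-algebra, which gives upper semicontinuity of norms. Their twisted regular representations on L²(𝔥) are faithful by amenability and vary strongly continuously, which gives lower semicontinuity.

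Suppose ω is nondegenerate. Then the hyperplane 𝔥\* × {1} is a single coadjoint orbit, so A_{s,ω} ≅ 𝒦. Kirillov's character formula [CG, MW] reads

$$\operatorname{Tr}(f)=(2\pi)^n\,|\operatorname{Pf}\omega|^{-1}f(0),\qquad f\in\mathcal S(\mathfrak h).\tag{4.1}$$

Thus the field has continuous trace over the nondegenerate cocycles.

We use two results of Dixmier and Douady [Di, 10.8.7–10.8.8]. Let the base be locally compact, second countable and finite-dimensional. Then a separable continuous field of infinite-dimensional Hilbert spaces is trivial, and a separable continuous-trace field with fibre 𝒦 is locally trivial.

Let Y be as in Section 2. Call a continuous map ω: Y → Ω **normalized** if |Pf ω_y| = (2π)ⁿ for all y. Put

$$\omega_{y,t}=t^{-1/n}\omega_y\quad(0<t<\infty),\qquad\omega_{y,\infty}=0.$$

Let 𝒞(ω) be the algebra of continuous sections of the field (A_{1,ω_{y,t}}) over Y × (0,∞] that vanish as t → 0.

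**Proposition 4.1.** *Let ω and ω′ be normalized, with Pf ω_y = Pf ω′_y for all y. Then there is a C(Y)-linear isomorphism 𝒞(ω) ≅ 𝒞(ω′) that is the identity on the fibres at t = ∞.*

*Proof.* The algebra A = C\*(H) is separable and of type I, so it is nuclear and satisfies the UCT. It is a 2n-fold iterated crossed product of ℂ by ℝ. Connes' natural isomorphism K_i(B⋊ℝ) ≅ K_{i+1}(B) [Co2] therefore gives K₀(A) = ℤ and K₁(A) = 0.

Let M be the group von Neumann algebra of H, with the Plancherel trace τ(f) = f(0). Then A ⊂ K_τ, because 𝒮(𝔥) ⊂ L²(τ).

A trivialization of the field over Y × (0,∞) defines a \*-homomorphism φ: A → 𝔅. Namely, φ(a) is the class of any continuous section equal to a at t = ∞. We check the Weyl law for φ, and then construct a trivialization for which its index can be computed.

**The Weyl law.** Let f ∈ C_c^∞(𝔥). By (4.1), for each k ≥ 1,

$$t^{-1}\operatorname{Tr}\big((f^*f)^k\big)=(f^*f)^k(0),$$

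where the products are taken in A_{1,ω_{y,t}}. As t → ∞, the right side converges, uniformly in y, to τ((f\*f)ᵏ) computed in A.

All the spectra lie in [0,‖f‖₁²]. By polynomial approximation, t⁻¹Tr g(f\*f) → τ(g(f\*f)) for every continuous g vanishing near 0. This gives (W) for f. By density it holds on A.

**The index at s = 0.** We use the harmonic oscillator computation of the Bott class; compare [ENN].

Let S be the complex spinor space of 𝔥. For a positively oriented orthonormal basis (x_j), let c_j be the self-adjoint Clifford generators, and let Γ = ∏_k (i c_{2k−1}c_{2k}) be the grading. Let P_j be the self-adjoint generator of the one-parameter group of x_j, affiliated with A_{0,ω}. Then [P_j,P_k] = −iω_{jk}. Put

$$D_\omega=\sum_jc_j\otimes P_j,\qquad\text{so that}\qquad D_\omega^2=\sum_jP_j^2-i\sum_{j<k}\omega_{jk}c_jc_k .$$

By Mehler's formula, exp(−ΣP_j²) is the Schwartz function

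$$(4\pi)^{-n}\det\!\Big(\frac{|\omega|}{\sinh|\omega|}\Big)^{1/2}\exp\!\Big(-\tfrac14\big\langle(|\omega|\coth|\omega|)\,x,x\big\rangle\Big),$$

where |ω| is the absolute value of the matrix of ω. This function depends continuously on ω in 𝒮(𝔥), including at ω = 0.

Hence exp(−D_ω²) and D_ω exp(−D_ω²) are continuous sections of End(S) ⊗ A_{0,ω}. By the Stone–Weierstrass theorem, so is g(D_ω) for every g ∈ C₀(ℝ). Therefore

$$p_\omega=\tfrac12\big(1-\Gamma(D_\omega+i)(D_\omega-i)^{-1}\big)$$

is a continuous field of projections with scalar part p₋ = (1−Γ)/2. At ω = 0, the operator D₀ is Clifford multiplication, and β = [p₀] − [p₋] is the Bott generator of K₀(C₀(𝔥\*)).

For nondegenerate ω, choose an orthonormal basis in which ω = Σ λ_k x\*_{2k−1} ∧ x\*_{2k} with all λ_k > 0. Its orientation is the sign of Pf ω. In this basis,

$$D_\omega^2=\sum_k\lambda_k\big(2\mathcal N_k+1-ic_{2k-1}c_{2k}\big),$$

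where the 𝒩_k are the number operators. So the kernel of D_ω is one-dimensional, and Γ acts on it by sign(Pf ω).

The spectral gap is uniform for ω = ω_y, y ∈ Y. So the kernel projections q_y ∈ End(S) ⊗ A_{0,ω_y} are continuous in y. Replacing D by RD and letting R → ∞ gives, over Y,

$$[p_{\omega_y}]-[p_-]=\operatorname{sign}(\operatorname{Pf}\omega_y)\,[q_y].\tag{4.2}$$

The spaces ℋ_y = (S\* ⊗ A_{0,ω_y}) q_y form a continuous field of Hilbert spaces, with A_{0,ω_y} = 𝒦(ℋ_y). Trivialize this field. The range of q_y in S ⊗ ℋ_y has the nowhere vanishing section q_y itself. So in this trivialization, the class (4.2) is the locally constant function sign(Pf ω_y), regarded as an element of K⁰(Y).

**The index at s = 1.** The field (A_{s,ω_{y,t}}) over [0,1] × Y × (0,∞) is a locally trivial bundle. By homotopy invariance of bundles, the trivialization just chosen on {0} × Y × {1} extends to the whole base. We use its restriction to s = 1 to define φ.

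Let 𝒜 be the algebra of sections of (A_{s,0}) over [0,1]. A complete flag of ideals of 𝔥 presents 𝒜 as an iterated crossed product of C[0,1] by ℝ, compatibly with evaluation at each s. By naturality of Connes' isomorphism, every evaluation K₀(𝒜) → K₀(A_{s,0}) is an isomorphism.

Let β̂ ∈ K₀(𝒜) be the class with value β at s = 0, and let β₁ be its value at s = 1. Then β₁ generates K₀(A) and does not depend on ω.

The trivialization defines a \*-homomorphism 𝒜 → 𝔅_{[0,1]×Y}, in the same way as φ. The index of the image of β̂ lies in K⁰([0,1]×Y), so its restrictions to the two ends agree. Hence

$$\operatorname{ind}K_0(\varphi)(\beta_1)=\operatorname{sign}(\operatorname{Pf}\omega_y).$$

**Conclusion.** The same construction for ω′ gives ψ: A → 𝔅 with the same Weyl law and the same index. Theorem 2.1 gives a unitary u ∈ 1 + 𝔅 conjugating φ to ψ.

Lift u to a continuous field of unitaries for t ≥ t₀, and extend it to 0 < t ≤ t₀ by making it constant in t. Conjugate each section by u(y,t) for finite t, and leave its value at t = ∞ unchanged.

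Since uφ(a)u\* = ψ(a), this preserves continuity at t = ∞ for sections whose value there is a constant a ∈ A. By C(Y)-linearity and density, it does so for all values in C(Y,A). Conjugation by u\* is the inverse map. ∎

## 5. Proofs of the main results

### Theorem B

Identify 𝔤/𝔷 and 𝔤′/𝔷′ with 𝔥. The Fourier transform along the centre identifies C\*(G) with the algebra of sections of (A_{1,ω_θ}) over 𝔷\* that vanish at infinity.

The function θ ↦ Pf ω_θ is homogeneous of degree n and vanishes only at 0. So

$$Y=\{\theta\in\mathfrak z^*:|\operatorname{Pf}\omega_\theta|=(2\pi)^n\}$$

is homeomorphic to a sphere. The map (y,t) ↦ t^{−1/n}y identifies 𝔷\* with the space obtained from Y × (0,∞] by collapsing Y × {∞} to a point. Therefore

$$C^*(G)\cong\{F\in\mathcal C(\omega): F(y,\infty)\text{ is independent of }y\}.\tag{5.1}$$

The same holds for G′, with a sphere Y′ of the same dimension.

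There is a homeomorphism Y → Y′ that preserves the sign of the Pfaffian. If dim 𝔷 ≥ 2, the signs are constant and agree by hypothesis. If dim 𝔷 = 1, use the hypothesis together with Pf(−ω) = (−1)ⁿ Pf ω.

The isomorphism of Proposition 4.1 now restricts to an isomorphism of the subalgebras (5.1). ∎

### Theorem A

The only nontrivial case of the Jacobi identity in 𝔤_λ is 1 + λ − (1+λ) = 0. The centre is ℝζ. For every λ, the quotient by the centre is the free two-step nilpotent algebra on three generators.

The cocycle pairs e_i with f_i with nonzero coefficients, so G_λ is regular. The quotient has dimension 6, so the orientation condition in Theorem B can be met by choosing the sign of θ. Hence the algebras C\*(G_λ) are all isomorphic. So are the algebras C\*(G_λ × ℝᵏ) = C\*(G_λ) ⊗ C₀(ℝᵏ).

To distinguish the groups, let 𝔤 = 𝔤_λ ⊕ ℝᵏ, with centre 𝔷. The space V = 𝔤/([𝔤,𝔤] + 𝔷) has basis e₁, e₂, e₃. The triple bracket descends to V and is given by

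$$[u,[v,w]]=\det(T_\lambda u,v,w)\,\zeta,\qquad T_\lambda=\operatorname{diag}(1,\lambda,-1-\lambda).$$

So 𝔤 determines T_λ up to conjugacy and a nonzero real factor. Exactly two eigenvalues, counted with multiplicity, have the same sign, and their ratio is λ or 1/λ. This determines λ ∈ (0,1]. ∎

### Theorem C

An abelian 𝔥 has an automorphism of negative determinant, so Theorem B gives (4) ⇒ (1). The implications (1) ⇒ (2) ⇒ (3) are standard. We prove (3) ⇒ (4), identifying unitary duals with spaces of coadjoint orbits [Br].

We have Ĝ = (𝔷\*∖0) ⊔ C, where C = 𝔥\* is the set of characters. The orbit over θ ≠ 0 is 𝔥\* × {θ}. This gives three properties.

- (a) C is Hausdorff in its relative topology.
- (b) If a sequence has two distinct limits, all its limits lie in C.
- (c) A sequence outside C with a limit in C converges to every point of C.

Let C′ be the image of C under a homeomorphism onto Ĝ′. It has the same properties. The group G′ is not abelian, since its dual is not Hausdorff. Write 𝔤′ = 𝔤′₁ ⊃ 𝔤′₂ ⊃ ⋯ for the lower central series.

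Let ℓ be a functional that vanishes on 𝔤′₃ but not on 𝔤′₂. Let 𝔯_ℓ be the radical of the form ℓ([·,·]). For s ≠ 0, the orbit of sℓ is sℓ + 𝔯_ℓ^⊥. As s → 0, the set of limits of these orbits is exactly 𝔯_ℓ^⊥, a nonzero space of characters.

By (b), these limits lie in C′. By (a), the orbits themselves lie outside C′ for small s. So (c) gives

$$C'=\mathfrak r_\ell^\perp.\tag{5.2}$$

In particular, C′ consists of characters.

Suppose 𝔤′₃ ≠ 0. Choose a functional μ that vanishes on 𝔤′₄ but not on 𝔤′₃. Choose x such that Lμ is nonzero on 𝔤′₂, where L is the transpose of ad x. Since L³μ = 0,

$$e^{L/s}\big(s\mu-\tfrac12L\mu\big)=s\mu+\tfrac12L\mu .$$

As s → 0, the orbits of these points converge to the orbits of both ½Lμ and −½Lμ. These two functionals vanish on 𝔤′₃, so their restrictions to 𝔤′₂ are constant along their orbits. The two limit orbits are therefore distinct, and neither is a character. This contradicts (b), so G′ is two-step.

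By (5.2), the radical 𝔯_ℓ is the same for all ℓ that are nonzero on 𝔤′₂. These ℓ span the dual of 𝔤′. Hence 𝔯_ℓ = 𝔷′ and C′ = 𝔷′^⊥.

If a character ℓ were nonzero on 𝔷′, the characters sℓ would lie outside C′ and converge only to 0, contradicting (c). So every ℓ that is nonzero on 𝔷′ has radical 𝔷′, and G′ is regular.

Finally, C is homeomorphic to C′, and 𝔷\*∖0 is homeomorphic to 𝔷′\*∖0. Invariance of domain gives the equalities of dimensions. ∎

### Corollary D

Take a closed coordinate ball B centred at x₀. Over B, trivialize the distribution and its normal bundle, of ranks 2n and m. The osculating brackets become a continuous family of forms ω_{x,θ} on the abelian algebra ℝ^{2n}. They are linear in θ ∈ ℝᵐ and nondegenerate for θ ≠ 0.

Rescale them to a normalized family ω over Y = B × S^{m−1}. As in (5.1), the section algebra of the osculating field over B consists of those F ∈ 𝒞(ω) for which F(x,θ,∞) is independent of θ.

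The family ω′_{x,θ} = ω_{x₀,θ} has the same Pfaffian as ω, because B is connected. Proposition 4.1 gives a C(B)-linear isomorphism of this section algebra with C(B, C\*(G_{x₀})), where G_{x₀} is the osculating group at x₀. ∎

### Two consequences

**Two-step counterexamples.** Let Δ be the complex determinant on ℂ². For 0 < λ < 1, consider on ℂ² ⊕ ℂ² the forms

$$\omega_\theta=(\theta_1\operatorname{Re}\Delta+\theta_2\operatorname{Im}\Delta)\oplus(\theta_1\operatorname{Re}\Delta+\lambda\theta_2\operatorname{Im}\Delta).$$

The Pfaffian is a nonzero multiple of (θ₁²+θ₂²)(θ₁²+λ²θ₂²), so these forms define regular two-step groups of dimension 10. The four complex roots of the Pfaffian have cross-ratio ((1−λ)/(1+λ))². This is an isomorphism invariant up to finitely many choices. So there is a continuum of non-isomorphic such groups, and by Theorem C they all have the same C\*-algebra.

**Lattices and large-scale geometry.** The groups G_λ of Theorem A are Carnot groups, so they are pairwise not quasi-isometric, by Pansu's theorem [Pa]. By Malcev's criterion [CG], G_λ contains a lattice when λ is rational, and only countably many G_λ contain one. Thus the C\*-algebra of a nilpotent Lie group determines neither its quasi-isometry type nor whether it contains a lattice.

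## References

[BB1] I. Beltiţă, D. Beltiţă, *On the isomorphism problem for C\*-algebras of nilpotent Lie groups*, J. Topol. Anal. 13 (2021); arXiv:1804.05562.

[BB2] I. Beltiţă, D. Beltiţă, *Strong C\*-rigidity of the Heisenberg groups*, arXiv:2508.08904.

[BB3] I. Beltiţă, D. Beltiţă, *On the C\*-algebras of linear dynamical systems*, arXiv:2511.20638.

[Br] I. Brown, *Dual topology of a nilpotent Lie group*, Ann. Sci. École Norm. Sup. 6 (1973).

[CG] L. Corwin, F. Greenleaf, *Representations of Nilpotent Lie Groups and Their Applications, Part I*, Cambridge Univ. Press, 1990.

[Co1] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976).

[Co2] A. Connes, *An analogue of the Thom isomorphism for crossed products of a C\*-algebra by an action of ℝ*, Adv. Math. 39 (1981).

[CPRW] R. Campos, D. Petersen, D. Robert-Nicoud, F. Wierstra, *Lie, associative and commutative quasi-isomorphism*, Acta Math. 233 (2024).

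[Cr] C. Cren, *Fields of Toeplitz algebras form the principal symbols of regular 2-step nilpotent groups*, arXiv preprint, December 2025.

[DE] M. Dadarlat, S. Eilers, *Asymptotic unitary equivalence in KK-theory*, K-Theory 23 (2001).

[Di] J. Dixmier, *C\*-Algebras*, North-Holland, 1977.

[EK] G. Elliott, D. Kucerovsky, *An abstract Voiculescu–Brown–Douglas–Fillmore absorption theorem*, Pacific J. Math. 198 (2001).

[ENN] G. Elliott, T. Natsume, R. Nest, *The Heisenberg group and K-theory*, K-Theory 7 (1993).

[ER] C. Eckhardt, S. Raum, *C\*-superrigidity of 2-step nilpotent groups*, Adv. Math. 338 (2018); arXiv:1801.06974.

[HR] J. Hjelmborg, M. Rørdam, *On stability of C\*-algebras*, J. Funct. Anal. 155 (1998).

[HW] S. Hua, S. White, *Uniqueness for embeddings of nuclear C\*-algebras into type II₁ factors*, arXiv:2601.08779.

[LL] Y.-F. Lin, J. Ludwig, *An isomorphism between group C\*-algebras of ax+b-like groups*, Bull. Lond. Math. Soc. 45 (2013).

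[Mi] E. Michael, *Continuous selections II*, Ann. of Math. 64 (1956).

[MW] C. Moore, J. Wolf, *Square integrable representations of nilpotent groups*, Trans. Amer. Math. Soc. 185 (1973).

[Pa] P. Pansu, *Métriques de Carnot–Carathéodory et quasiisométries des espaces symétriques de rang un*, Ann. of Math. 129 (1989).

[Ri] M. Rieffel, *Continuous fields of C\*-algebras coming from group cocycles and actions*, Math. Ann. 283 (1989).

[Sc] C. Schafhauser, *Subalgebras of simple AF-algebras*, Ann. of Math. 192 (2020).

[Sz] G. Szabó, *The uniqueness theorem for Kasparov theory*, arXiv:2601.23029.
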